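\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{lem}[theo]{{\sc Lemma}}

\title{Liouville quantum gravity from Bergman metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Background independent probability measures are constructed on the spaces of Bergman metrics of degree $k$ on a compact Riemann surface of positive genus. As $k\to\infty$ they converge to the Liouville measure on metrics of fixed area, for every matter central charge less than one. The random metric is the Bergman metric which maximizes its pairing with a free field minus $Q/2$ times its entropy. The degree is the only cutoff, and no coupling is renormalized. The relation $Q=2/\gamma+\gamma/2$ and the David--Distler--Kawai string susceptibility are derived in the limit.
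\end{abstract}

\maketitle

\section{Introduction}

Ferrari, Klevtsov and Zelditch \cite{FKZ} proposed to define path integrals over the metrics of fixed area on a Riemann surface $M$ as large $k$ limits of integrals over the spaces $\bcal_k\simeq SL(N_k,\C)/SU(N_k)$ of Bergman metrics. The degree $k$ is then an ultraviolet cutoff which makes no reference to a background metric. Klevtsov and Zelditch \cite{KZ} studied the heat kernel measures on $\bcal_k$, which concentrate at the background metric. They posed the problem of constructing measures on $\bcal_k$ which tend instead to the Liouville measure on metrics of fixed area. Liouville theory has since been constructed by probabilistic methods \cite{DKRV,DRV,GRV}, and it is pointed out in \cite{GRV} that its link with Bergman metrics had not been established.

In this article we construct such measures. The only parameter in their definition is the background charge $Q>2$, which corresponds to the matter central charge $25-6Q^2<1$. The limit involves the number $\ga$ determined by
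\begin{equation}\label{KPZ}
Q=\frac2\ga+\frac\ga2,\qquad 0<\ga<2 .
\end{equation}
This relation of \cite{KPZ,Da,DK} is usually imposed, so as to make the renormalized exponential $e^{\ga h}$ covariant. Here it is produced by the geometry of $\bcal_k$.

\subsection{Main results}
Let $M$ be a compact Riemann surface of genus $\mathbf g$, let $\chi=2-2\mathbf g$, and let $L\to M$ be a line bundle of degree one. Fix a power of two $k_0\ge 2\mathbf g+1$. All degrees below are at least $k_0$. For a basis $\{s_i\}$ of $H^0(M,L^k)$ and a positive definite Hermitian matrix $P$, the Bergman metric is the form of unit area
$$\om_P=\frac1k\,dd^c\log\sum_{i,j}\bar s_iP_{ij}s_j,\qquad dd^c=\frac i{2\pi}\partial\bar\partial .$$
These forms make up $\bcal_k$. We write $\overline\bcal_k$ for the larger set obtained by allowing semidefinite $P$ for which $\bar sPs$ has no zero.

Let $g_0$ be a conformal metric with area form $\om_0$ and scalar curvature $R_0$. For a distribution $h$ on $M$, define
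\begin{equation}\label{Edef}
E_h(\om)=\int_M h\,\om-\frac Q2\int_M\log\frac{\om}{\om_0}\;\om,\qquad F_k(h)=\sup_{\om\in\bcal_k}E_h(\om).
\end{equation}
The second integral is the entropy, which is the leading term of the Mabuchi energy. If $h$ is smooth, the maximizer of $E_h$ among all forms of unit area is proportional to $e^{2h/Q}\om_0$, the metric of classical Liouville theory.

Let $X$ be the Gaussian free field of mean zero on $(M,g_0)$, with covariance $-\log d(x,y)+O(1)$. For $h=X+f$ with $f$ smooth, let $\mcal_h=\lim_{\ep\to0}\ep^{\ga^2/2}e^{\ga h_\ep}\om_0$ be the Liouville area measure, defined by circle averages $h_\ep$.

\begin{theo}\label{MAIN1}
Let $Q>2$, let $\ga$ be given by \eqref{KPZ}, and let $h=X+f$ with $f\in C^\infty(M)$.
\begin{enumerate}
\item Almost surely $E_h$ has a unique maximizer $\om_k(h)$ in $\overline\bcal_k$, with value $F_k(h)$.
\item There is a constant $c_Q\in(0,\infty)$, depending only on $Q$, such that
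$$F_k(h)-\frac\ga4\log k\longrightarrow\frac1\ga\log\bigl(c_Q\,\mcal_h(M)\bigr)\quad\text{in probability.}$$
\item $\om_k(h)\to\mcal_h/\mcal_h(M)$ weakly, in probability. The same holds for any random $\om_k'\in\overline\bcal_k$ with $F_k(h)-E_h(\om'_k)\to0$ in probability.
\end{enumerate}
\end{theo}

We now integrate over $h$, with the free action $S_{g_0}(h)=\frac1{4\pi}\int(|\nabla h|^2+QR_0h)\,\om_0$. The constant mode of $h$ is fixed by the constraint $F_k(h)=\frac Q2\log k$. This says that $h-\frac Q2\log(k\om_k/\om_0)$ has mean zero in the metric $k\om_k$ of area $k$. With $W=\exp(-\frac Q{4\pi}\int R_0X\om_0)$, the resulting probability measure on $\overline\bcal_k$ is
\begin{equation}\label{muk}
\int\Phi\,d\mu_k=\frac1{Z_k}\,\E\bigl[W_k\,\Phi(\om_k(X))\bigr],\qquad W_k=W\,e^{Q\chi\,(F_k(X)-\frac Q2\log k)},\quad Z_k=\E\,W_k .
\end{equation}
It has a version at positive temperature, which lives on $\bcal_k$ itself and has a density with respect to Haar measure. Let $\pi_k$ be the heat kernel measure of \cite{KZ} at any fixed time, started from the $L^2$ inner product of the constant curvature metric. Put
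\begin{equation}\label{mukb}
d\mu_{k,\beta}(P)=\frac1{Z_k}\,\E\left[W_k\,\frac{e^{\beta E_X(\om_P)}}{\int e^{\beta E_X}\,d\pi_k}\right]d\pi_k(P).
\end{equation}
For $\mathbf g\ge1$, the Liouville measure on metrics of unit area \cite{DRV,GRV} is the probability measure
\begin{equation}\label{muL}
\int\Phi\,d\mu_L=\frac1{Z_L}\,\E\left[W\,\mcal_X(M)^{Q\chi/\ga}\;\Phi\Bigl(\frac{\mcal_X}{\mcal_X(M)}\Bigr)\right].
\end{equation}

\begin{theo}\label{MAIN2}
Let $\mathbf g\ge1$ and $Q>2$.
\begin{enumerate}
\item For each $k$, the measures $\mu_k$ and $\mu_{k,\beta}$ are independent of the basis of sections and of the background metric. The partition function satisfies
$$Z_k(e^\tau g_0)=Z_k(g_0)\,e^{\frac{Q^2}{16\pi}S_L(\tau)},\qquad S_L(\tau)=\int_M(|\nabla\tau|^2+2R_0\tau)\,\om_0 .$$
\item As $k\to\infty$, $\mu_k\to\mu_L$ weakly, and
$$Z_k\sim c_Q^{Q\chi/\ga}\,Z_L\;k^{-Q\chi/\ga}.$$
\item If $\beta_k\to\infty$ sufficiently fast, then also $\mu_{k,\beta_k}\to\mu_L$.
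\end{enumerate}
\end{theo}

Thus $Z_k$ is asymptotic to a multiple of $k^{\ga_{\rm str}-2}$, where $\ga_{\rm str}=2-Q\chi/\ga$ is the string susceptibility of \cite{Da,DK}. The degree plays the role of the number of faces of a random triangulation.

\subsection{Comparison with earlier work}
It is observed in \cite{FKZ} that a measure which is already given on the space of metrics can be approximated by pushing it forward to $\bcal_k$. That procedure takes the continuum theory as its input, whereas \eqref{muk} involves neither $\ga$ nor the measure $\mcal_h$. The Mabuchi--Liouville integral of \cite{LRV} is constructed directly in the continuum. Random planar maps give a different background independent discretization, for which convergence under conformal embeddings is known in several models; see \cite{HS,HY,Op}.

The idea that a cutoff measured in the random metric turns $2/Q$ into $\ga$, through a first passage problem, goes back to \cite{DS}. It underlies the dyadic subdivisions of \cite{GHPR,APPS} and the physical derivation of \eqref{KPZ} in \cite{CIM}. In those works the cutoff is imposed by a stopping rule. Here it has to be extracted from a global constraint on holomorphic maps. Convergence of other functionals of the free field to $\mcal_h$ is proved in \cite{GS,BW}. Our argument borrows from subadditive homogenization \cite{DM} and from the renewal theory of branching processes \cite{Ne}. Sampling by maximizing a randomly perturbed functional is familiar in statistics \cite{PY}.

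\subsection{Discussion}
A Bergman metric of degree $k$ and area $k$ has curvature bounded above by a universal constant. It therefore cannot follow the field on scales which carry less than one unit of area (\S\ref{BERG}). In \S\ref{LOCAL} we localize the variational problem and replace $k$ by a chemical potential $\la$. The local maximum is subadditive and scales exactly, which forces it to grow like $e^{\ga\la}\mcal_h$. In \S\ref{GLUE} we show that local maximizers extend to global Bergman metrics at negligible cost. In \S\ref{LARGEK} we return from $\la$ to $k$.

The measures \eqref{muk} are not obtained by restricting the Liouville action to $\bcal_k$ and integrating against Haar measure, and we make no claim about that integral. We give no rate for $\beta_k$. Theorem \ref{MAIN1} includes the sphere, but there $Z_L$ is infinite, and the vertex insertions which make it finite are not treated.

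\section{\label{BERG}Bergman metrics}

We use the formula \eqref{Edef} for nonnegative forms of any total area.

\subsection{Products}
If $\om_P\in\overline\bcal_k$, then $\om_{P+\ep I}\to\om_P$ smoothly. Hence $F_k$ is also the supremum of $E_h$ over $\overline\bcal_k$. Multiplying sections shows that $(j\om+l\om')/(j+l)\in\overline\bcal_{j+l}$ when $\om\in\overline\bcal_j$ and $\om'\in\overline\bcal_l$. Since $E_h$ is concave,
\begin{equation}\label{super}
(j+l)F_{j+l}\ge jF_j+lF_l .
\end{equation}

\subsection{Local Bergman densities}
By a \emph{weight} we mean a compactly supported $C^2$ function $\psi\ge0$ on $\C$, with connected support, such that $|\nabla\psi|+|\Delta\psi|\le C\sqrt\psi$. Let $\acal(\psi)$ be the set of densities
\begin{equation}\label{density}
\nu=\frac1{4\pi}\Delta\log\|\mathbf f\|^2=\frac{\|\mathbf f\wedge\mathbf f'\|^2}{\pi\|\mathbf f\|^4},
\end{equation}
where $\mathbf f$ is a holomorphic map from a neighborhood of $\operatorname{supp}\psi$ to $\C^N\setminus\{0\}$, and $N$ is arbitrary. This set contains $0$ and is closed under sums. In any chart it contains $k\om$ for all $k$ and all $\om\in\overline\bcal_k$. Since $\log\|\mathbf f\wedge\mathbf f'\|^2$ is subharmonic,
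\begin{equation}\label{curv}
\Delta\log\nu\ge-8\pi\nu .
\end{equation}

We decompose $\nu$ according to its size. Fix a smooth nonincreasing function $\Theta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[2,\infty)$. Put
$$\nu^{[n]}=\nu\,\Theta(\log\nu-2n),\qquad \nu_0=\nu^{[0]},\qquad\nu_n=\nu^{[n]}-\nu^{[n-1]}\quad(n\ge1).$$
Then $\nu=\sum_n\nu_n$ and $0\le\nu_n\le e^{2n+2}$. For $n\ge1$ we have $\log\nu\ge2n-2$ on the support of $\nu_n$.

\begin{lem}\label{GRAD}
For $\nu\in\acal(\psi)$ and $n\ge0$,
$$\int\psi\,|\nabla\nu^{[n]}|+\int|\nabla\psi|\,\nu^{[n]}\le C_\psi\,e^{n}\Bigl(1+\int\psi\nu\Bigr).$$
\end{lem}

\begin{proof}
Let $R=e^{2n+2}$, $m=\int\psi\nu$ and $G(x)=R\log(1+x/R)\le\sqrt{Rx}$. We may assume that the zeros of $\nu$ are isolated. Away from them, \eqref{curv} gives
$$\Delta G(\nu)\ge\frac{R^2}{(R+\nu)^2}\,\frac{|\nabla\nu|^2}{\nu}-8\pi R\nu .$$
Integrating against $\psi$, we get
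$$\int_{\nu\le R}\psi\,\frac{|\nabla\nu|^2}\nu\le32\pi Rm+C\sqrt R\int\sqrt{\psi\nu}\le CR(1+m).$$
Since $|\nabla\nu^{[n]}|\le C|\nabla\nu|\mathbf 1_{\nu\le R}$, the Cauchy--Schwarz inequality bounds the first term of the lemma. The second term is at most $C\sqrt R\int\sqrt{\psi\nu}$.
\end{proof}

\section{\label{FREE}The free field}

We recall some standard facts, referring to \cite{BP,DS,HMP}. Let $H$ be the centered Gaussian field on the unit disc $\D$ with covariance $-\log|z-w|$.

\subsection{Markov property and scaling}
On an open set $U\subset\D$ we have $H=H^0+\hh$, where $H^0$ is a Dirichlet free field on $U$ and $\hh$ is an independent Gaussian harmonic function. The restrictions of $H^0$ to different components of $U$ are independent. If $U=\D$, then $\hh(0)=0$. If $x+r\D\subset\D$, then
\begin{equation}\label{Hscale}
H(x+r\,\cdot)\overset{\rm law}=H+\ncal_r,
\end{equation}
where $\ncal_r$ is an independent centered Gaussian constant of variance $\log(1/r)$.

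For a conformal chart $\kappa:U\to M$ with $U\subset\D$, and $h=X+f$, put
$$h^\kappa=h\circ\kappa+\frac Q2\log\frac{\kappa^*\om_0}{d^2z}.$$
By the Markov property of $X$, we can couple $h$ and $H$ so that $h^\kappa-H$ is a smooth Gaussian function on $U$. In the chart, $\mcal_h$ becomes $\mcal_{h^\kappa}=\lim\ep^{\ga^2/2}e^{\ga h^\kappa_\ep}d^2z$. We have $\mcal_{H+u}=e^{\ga u}\mcal_H$ for continuous $u$, and $\E\,\mcal_H(\psi)=\int\psi$. The mass of a compact set has moments of all orders $0<p<4/\ga^2$, and $\mcal_h(M)$ also has all negative moments.

\subsection{Regularity}
Let $\rho_r$ be a smooth radial mollifier supported in the disc of radius $r$. From now on $h_r=h*\rho_r$. Let $h$ be $H$ or $h^\kappa$, let $S$ be a compact subset of its domain, and let $\delta>0$. There are finite random variables $\Xi,\Xi'$ such that, for $r\le r_0$ and Lipschitz $g$ supported in $S$,
\begin{equation}\label{reg}
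|\langle h-h_r,g\rangle|\le\Xi\,r^{1-\delta}\|\nabla g\|_{L^1},\qquad\sup_S|h_r|\le(2+\delta)\log\frac1r+\Xi' .
\end{equation}
The variable $\Xi$ is a multiple of a local $B^{-\delta}_{\infty,\infty}$ norm of $h$, and so has Gaussian tails. The second inequality is the usual bound on thick points. By a partition of unity, $h=X+f$ satisfies
\begin{equation}\label{regM}
\Bigl|\int_Mhg\,\om_0\Bigr|\le\Xi''\Bigl(\log\frac1r\,\|g\|_{L^1}+r^{1/2}\|g\|_{W^{1,1}}\Bigr),\qquad r\le\tfrac12,
\end{equation}
with $\Xi''$ finite almost surely.

\subsection{Lower tails of convex functionals}
The following use of Ehrhard's inequality \cite{Eh} is taken from \cite{PV}.

\begin{lem}\label{EHR}
Let $\Psi_k$ be convex lower semicontinuous functions on $H^{-1}(M)$ such that the family $\{\Psi_k(h)\}$ is tight. Then there is $A$ such that $\Prob(\Psi_k(h)\le-t)\le e^{-t^2/2A^2}$ for all $k$ and $t\ge A$.
\end{lem}

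\begin{proof}
Let $\phi$ be the standard normal distribution function. By Ehrhard's inequality, $t\mapsto\phi^{-1}(\Prob(\Psi_k(h)\le t))$ is concave. By tightness there is $A$ such that, for all $k$, this function is at most $-1$ at $-A$ and at least $1$ at $A$. It is then at most $-t/A$ at $-t\le-A$.
\end{proof}

\section{\label{LOCAL}The local problem}

For a planar field $h$, a weight $\psi$ and $\la\in\R$, define
$$\ecal_h(\nu;\psi)=\langle h,\psi\nu\rangle-\frac Q2\int\psi\,\nu\log\nu,\qquad V_\la(h;\psi)=\sup_{\nu\in\acal(\psi)}\ecal_{h+\la}(\nu;\psi).$$
The function $V_\la(h;\psi)$ is nonnegative and convex in $h$, and is nondecreasing in $\la$. If $u\le a$ on the support of $\psi$, then $V_\la(h+u;\psi)\le V_{\la+a}(h;\psi)$.

We use weights which can be subdivided exactly. Let $B$ be the cardinal spline obtained by convolving five copies of $\mathbf 1_{[0,1]}$, and put
$$b(x+iy)=B(5x+\tfrac52)B(5y+\tfrac52),\qquad b_{x,r}(z)=b\Bigl(\frac{z-x}r\Bigr).$$
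Since $B$ vanishes to fourth order at $0$ and $5$, the function $b$ is a weight. Its support is $S=[-\frac12,\frac12]^2\subset\D$. Iterating the identity $B(t)=2^{-4}\sum_j\binom5jB(2t-j)$ gives, for $r=2^{-n}$,
\begin{equation}\label{refine}
b=\sum_ic_ib_i,\qquad b_i=b_{x_i,r},\quad0<c_i\le1,\quad\sum_ic_i=r^{-2}.
\end{equation}
Here $x_i$ runs over those points of a square lattice of mesh $r/5$ for which $\operatorname{supp}b_i\subset S$. The translates $b_{x,r}$ over the whole lattice sum to $1$. Linearity of $\ecal$ in the weight, and the substitution $\nu\mapsto r^2\nu(x+r\,\cdot)$, give
\begin{equation}\label{sub}
V_\la(h;b)\le\sum_ic_iV_\la(h;b_i),\qquad V_\la(h;b_{x,r})=V_{\la+Q\log r}\bigl(h(x+r\,\cdot);b\bigr).
\end{equation}
We abbreviate $V_\la=V_\la(H;b)$. The aim of this section is the following.

\begin{theo}\label{LOC}
There are $c\in(0,\infty)$ and $p>1$, depending only on $Q$, such that $e^{-\ga\la}V_\la$ is bounded in $L^p$ for $\la\ge0$ and converges in $L^1$ to $c\,\mcal_H(b)$ as $\la\to\infty$.
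\end{theo}

We shall repeatedly use the fact that $2-Qq+q^2/2$ vanishes at $q=\ga$ and at $q=4/\ga$, and is negative in between.

\subsection{A first bound}

\begin{prop}\label{CRUDE}
For each $q\in(\ga,4/\ga)$ there is $p>1$ such that $\|V_\la\|_{L^p}\le Ce^{q\la}$ for $\la\ge0$.
\end{prop}

\begin{proof}
For any weight $\psi$ supported in $S$, write $\ecal_{h+\la}(\nu;\psi)=\sum_n\ecal_n$, where
$$\ecal_n=\langle h+\la,\psi\nu_n\rangle-\frac Q2\int\psi\,\nu_n\log\nu .$$
Let $0<\delta<1$ and $r_n=r_0e^{-(1+\delta)n}$. Lemma \ref{GRAD} and the first inequality of \eqref{reg}, used with $\delta/4$, give
\begin{equation}\label{level}
\ecal_n\le\int\psi\,\nu_n\Bigl(h_{r_n}+\la-\frac Q2\log\nu\Bigr)+C\,\Xi\,e^{-\delta n/2}\Bigl(1+\int\psi\nu\Bigr).
\end{equation}
Take $h=H$ and $\psi=b$, and sum over $n$. The term $C\Xi\int b\nu$ is absorbed by replacing $\la$ with $\la+C\Xi$. Since $-\nu_0\log\nu\le1$, we obtain
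$$V_\la\le C(1+\Xi)+C\sum_{n\ge0}e^{2n}\int_S\bigl(H_{r_n}+\la+C\Xi+Q-Qn\bigr)_+ .$$
Now use $y_+\le e^{qy}/q$. The variance of $H_{r_n}(z)$ is $(1+\delta)n+O(1)$, and $\Xi$ has all exponential moments. By H\"older's inequality, the $L^p$ norm of the $n$th term is at most
$$Ce^{q\la}\exp\Bigl(n\bigl(2-Qq+\tfrac12(p+\delta)(1+\delta)q^2\bigr)\Bigr).$$
This is summable when $\delta$ and $p-1$ are small.
\end{proof}

\subsection{The mean}

\begin{prop}\label{MEAN}
The function $v(\la)=e^{-\ga\la}\,\E V_\la$ has a finite positive limit as $\la\to\infty$.
\end{prop}

\begin{proof}
\emph{Boundedness.} By \eqref{Hscale} and \eqref{sub} with $r=\frac12$, we have $\E V_\la\le4\,\E V_{\la+\ncal_{1/2}-Q\log2}$. Tilting the Gaussian variable and using \eqref{KPZ}, this becomes
$$v(\la)\le\E\,v(\la-\xi),\qquad\xi\sim N\bigl((Q-\ga)\log2,\ \log2\bigr).$$
Let $\la_n=\la-\xi_1-\dots-\xi_n$ be the corresponding random walk. For $0\le y<\la$, let $T$ be the first time at which $\la_n\le y$. Proposition \ref{CRUDE} with $q=2$ gives $v(x)\le Ce^{(2-\ga)x}$ for $x\ge0$, and $\E e^{-(2-\ga)\xi}<1$. So $\E[v(\la_n);T>n]\to0$, and optional stopping gives
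\begin{equation}\label{stop}
v(\la)\le\E\,v(\la_T).
\end{equation}
The law of $\xi$ is log-concave, so the overshoot $y-\la_T$ is stochastically dominated by $\xi$ conditioned to be positive. Also $v(x)\le Ce^{-\ga x}$ for $x\le0$. Taking $y=0$ shows that $v$ is bounded on $[0,\infty)$.

\emph{Convergence.} Let $\bar v=\limsup v$, and suppose that $\liminf v<\bar v$. Since $\E V_\la$ is nondecreasing, there are $\ep,\delta>0$ and arbitrarily large $y$ such that $v\le\bar v-\ep$ on $[y-\delta,y]$. The walk stops in this interval with probability at least some $\theta>0$, independent of $\la$ and $y$. By \eqref{stop}, for all $\la>y$,
$$v(\la)\le\sup_{x\ge y/2}v(x)-\theta\ep+o(1)\qquad(y\to\infty).$$
Letting $\la\to\infty$ and then $y\to\infty$ gives a contradiction.

\emph{Positivity.} To a dyadic square $D\subset[-\frac14,\frac14]^2$, with center $x$ and side $r_D$, we attach the round bubble
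$$u_D(z)=\frac{r_D^2}{\pi(r_D^2+|z-x|^2)^2}\in\acal(b).$$
Let $D_1,D_2,\dots,D_N$ be disjoint, listed by decreasing size. For $i\le j$ we have $u_{D_i}(z)\le C\int_{D_i}(r_{D_j}+|z-y|)^{-4}d^2y$. Hence $\sum_{i\le j}u_{D_i}\le Cr_{D_j}^{-2}$. Adding the bubbles one at a time and using the convexity of $x\log x$, we find that $\nu=\sum_ju_{D_j}$ satisfies $\nu\log\nu\le\sum_ju_{D_j}(C-2\log r_{D_j})$. Therefore
\begin{equation}\label{bubbles}
V_\la\ge\sum_j\langle b,u_{D_j}\rangle\,(a_{D_j}-C_1),\qquad a_D=\frac{\langle H,bu_D\rangle}{\langle b,u_D\rangle}+Q\log r_D+\la .
\end{equation}
The numbers $\langle b,u_D\rangle$ are bounded below. With $t_D=\log(1/r_D)$, we have $\operatorname{Cov}(a_D,a_{D'})=t_D+O(1)$ whenever $D'\subseteq D$.

Call $D$ good if $|t_D-\la/(Q-\ga)|\le\sqrt\la$ and $a_D\in[C_1+1,C_1+2]$. For each admissible value $t$ of $t_D$, the expected number of good squares is comparable to
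$$e^{2t}\,t^{-1/2}e^{-(Qt-\la)^2/2t}\asymp\la^{-1/2}e^{\ga\la}.$$
So the expected total number is comparable to $e^{\ga\la}$. Let $D'\subset D$ and $s=t_{D'}-t_D$. Given the value of $a_D$ for a good $D$, the variable $a_{D'}$ is Gaussian with mean $-Qs+O(1)$ and variance $s+O(1)$. The expected number of good squares inside a good square is thus at most $C\sum_se^{2s-Q^2s/2}$, which is finite because $Q>2$.

Now retain each good square independently with a small probability $\theta$, and discard those which contain another retained square. The remaining squares are disjoint. Their expected number is at least a constant times $\theta(1-C\theta)e^{\ga\la}$. By \eqref{bubbles}, $\liminf v>0$.
\end{proof}

We define $c$ by $\lim v=c\int b=c\,\E\mcal_H(b)$.

\subsection{Moments}
Fix $p\in(1,2]$ such that $2p<4/\ga$ and Proposition \ref{CRUDE} holds with $q=2$. Let $w(\la)=\E V_\la^p$. We show that
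\begin{equation}\label{Lp}
w(\la)\le Ce^{p\ga\la},\qquad\la\ge0 .
\end{equation}
Let $r=2^{-n}\le\frac14$. Split the indices in \eqref{refine} into a bounded number of classes, in each of which the discs $x_i+r\D$ are disjoint. Within a class, the variables $V_\la(H;b_i)$ are independent given the harmonic part $\hh$ of $H$ on the union of the discs. By convexity and Jensen's inequality, $\E V_\la(H^0;b)\le\E V_\la$ for the Dirichlet field $H^0$ on $\D$. Hence, by \eqref{sub} and Proposition \ref{MEAN},
$$\E[V_\la(H;b_i)\mid\hh]\le C\bigl(1+e^{\ga(\la+s_i)}\bigr),\qquad s_i=\sup_{\operatorname{supp}b_i}\hh .$$
Independent nonnegative variables satisfy $\E(\sum\xi_i)^p\le(\sum\E\xi_i)^p+\sum\E\xi_i^p$. It follows that, for $\la\ge0$,
$$w(\la)\le C_r\,e^{p\ga\la}+C\,r^{-2}\,\E\,w(\la+\ncal_r+Q\log r),$$
with $C$ independent of $r$. Both $q=p\ga$ and $q=2p$ lie in $(\ga,4/\ga)$. We can therefore fix $r$ so that $Cr^{-2}\E e^{q(\ncal_r+Q\log r)}\le\frac12$ for both values.

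The quantity $A_\ep=\sup_{\la\ge0}w(\la)/(e^{p\ga\la}+\ep e^{2p\la})$ is finite for $\ep>0$, by Proposition \ref{CRUDE}. Since $w\le w(0)$ on the negative axis, the recursion gives $A_\ep\le C_r'+\frac12A_\ep$. Letting $\ep\to0$ proves \eqref{Lp}.

\subsection{Law of large numbers}
We complete the proof of Theorem \ref{LOC}. Put
$$Y_\la(h;\psi)=e^{-\ga\la}V_\la(h;\psi)-c\,\mcal_h(\psi).$$
We know that $\E Y_\la(H;b)\to0$ and that $\|Y_\la(H;b)\|_{L^p}\le C(1+e^{-\ga\la})$ for all real $\la$. By scaling,
\begin{equation}\label{Yscale}
Y_\la(H;b_{x,r})\overset{\rm law}=r^{\ga Q}e^{\ga\ncal_r}\,Y_{\la+\ncal_r+Q\log r}(H;b).
\end{equation}
Note that $\E\,r^{\ga Q}e^{\ga\ncal_r}=r^2$. Dominated convergence gives
\begin{equation}\label{Ybounds}
\E Y_\la(H;b_{x,r})\to0,\qquad\limsup_{\la\to\infty}\E|Y_\la(H;b_{x,r})|^p\le Cr^{2+\zeta},
\end{equation}
where $\zeta=p\ga Q-p^2\ga^2/2-2>0$.

First we show that conditioning on a distant harmonic part has little effect. Let $R$ be large, let $\psi=b_{0,1/R}$, and write $H=H^0+\hh$ on $\D$. We claim that
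\begin{equation}\label{cond}
\limsup_{\la\to\infty}\ \E\,\bigl|\E[Y_\la(H;\psi)\mid\hh]\bigr|\le CR^{-5/2}.
\end{equation}
Let $H'=H^0+\hh'$, where $\hh'$ is an independent copy of $\hh$. Then $\E[Y_\la(H';\psi)\mid\hh]=\E Y_\la(H;\psi)\to0$, so it suffices to bound $\E|Y_\la(H;\psi)-Y_\la(H';\psi)|$. Since $\hh(0)=\hh'(0)=0$, we have $|H-H'|\le\ep:=R^{-1/2}$ on the support of $\psi$, outside an event of probability $Ce^{-R/C}$. By H\"older's inequality and \eqref{Ybounds}, the exceptional event contributes $O(e^{-R/C'})$. On its complement, the difference is at most
$$e^{-\ga\la}\bigl(V_{\la+\ep}(H;\psi)-V_{\la-\ep}(H;\psi)\bigr)+C\ep\,\mcal_H(\psi).$$
By \eqref{Ybounds}, the mean of this expression is at most $C\ep R^{-2}+o(1)$. This proves \eqref{cond}.

Now take $r=2^{-n}\ll1/R$. Split the indices in \eqref{refine} into $CR^2$ classes, in each of which the discs $x_i+Rr\D$ are disjoint. Let $Y_i=Y_\la(H;b_i)$, and let $\bar Y_i$ be its conditional mean given the harmonic part of $H$ on the discs of its class. Rescaling the $i$th disc to $\D$ as in \eqref{Yscale}, we deduce from \eqref{cond} that
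$$\limsup_\la\E|\bar Y_i|\le C(Rr)^2R^{-5/2}=Cr^2R^{-1/2}.$$
Within a class, the variables $Y_i-\bar Y_i$ are conditionally independent and centered. The inequality $\E|\sum\xi_i|^p\le2\sum\E|\xi_i|^p$ of \cite{BE}, together with \eqref{Ybounds}, gives
$$\limsup_\la\ \E\Bigl|\sum_ic_iY_i\Bigr|\le CR^{-1/2}+CR^2r^{\zeta/p}.$$
By \eqref{sub}, $Y_\la(H;b)\le\sum_ic_iY_i$. Letting $r\to0$ and then $R\to\infty$ shows that the positive part of $Y_\la(H;b)$ tends to $0$ in $L^1$. Since its mean tends to $0$, so does $\E|Y_\la(H;b)|$. \qed

\subsection{Other fields}

\begin{prop}\label{TRANS}
Let $\kappa$ be a chart defined near $S$, and let $\psi$ be $b$ or one of the $b_i$. Then $e^{-\ga\la}V_\la(h^\kappa;\psi)\to c\,\mcal_{h^\kappa}(\psi)$ in $L^1$. For $\la\ge0$ the left side is bounded in $L^1$, uniformly over compact families of charts.
\end{prop}

\begin{proof}
By \eqref{Yscale}, convergence holds for $H$. By the Cameron--Martin theorem, it holds in probability for $H+u$ whenever $u\in C_c^\infty(\D)$ is deterministic.

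Write $h^\kappa=H+u$ near $S$, with $u$ random and continuous. With probability close to one, $u$ is within $\ep$ on $S$ of one of finitely many deterministic smooth functions $u_j$. In that case $V_\la(h^\kappa;\psi)$ lies between $V_{\la-\ep}(H+u_j;\psi)$ and $V_{\la+\ep}(H+u_j;\psi)$. This gives convergence in probability.

Finally, $V_\la(h^\kappa;\psi)\le\sum_{j\ge0}\mathbf 1\{\sup_S|u|>j-1\}\,V_{\la+j}(H;\psi)$, and $\sup_S|u|$ has Gaussian tails. By H\"older's inequality and \eqref{Lp}, $e^{-\ga\la}V_\la(h^\kappa;\psi)$ is bounded in $L^{p'}$ for $1<p'<p$.
\end{proof}

\section{\label{GLUE}From local to global Bergman metrics}

We return to $M$ and to $h=X+f$. The global analogue of $V_\la$ is
\begin{equation}\label{Gdef}
\gcal_\la=\sup_j\ \sup_{\om\in\bcal_j}E_{h+\la}(j\om)=\sup_j\ j\Bigl(F_j(h)-\frac Q2\log j+\la\Bigr).
\end{equation}

\begin{theo}\label{GLOB}
Each $\gcal_\la$ is finite almost surely, and $e^{-\ga\la}\gcal_\la\to c\,\mcal_h(M)$ in probability.
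\end{theo}

\subsection{The upper bound}
Give $M$ a conformal metric of constant curvature. For each unit tangent vector $\xi$, let $\kappa_\xi$ map $\D$ conformally onto the geodesic disc of a fixed small radius, with center and direction given by $\xi$. The isometry group of the universal cover is transitive, so the function $\int b\circ\kappa_\xi^{-1}\,d\xi$ is constant on $M$, where $d\xi$ is the invariant measure. Normalize $d\xi$ so that the constant is $1$. Then
$$E_{h+\la}(\nu)=\int\ecal_{h^{\kappa_\xi}+\la}(\kappa_\xi^*\nu;b)\,d\xi,\qquad\text{so}\qquad\gcal_\la\le\int V_\la(h^{\kappa_\xi};b)\,d\xi .$$
By Proposition \ref{TRANS} the right side is integrable, and after multiplication by $e^{-\ga\la}$ it converges in $L^1$ to $c\,\mcal_h(M)$.

\subsection{An extension lemma}
Fix a chart $\kappa$ defined near $S$, and a scale $r$ in \eqref{refine}. Let $\psi$ be the sum of those $b_i$ whose support does not meet $\partial S$. Then $\psi$ is a weight, $0\le\psi\le1$, and $\psi=1$ at distance at least $r$ from $\partial S$. It is the product of two functions of one variable, each a convolution of indicator functions of intervals. So $\psi$ is log-concave and its superlevel sets are convex.

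We identify forms in the chart with their densities. The next lemma is proved by the $L^2$ method used for Bergman approximation in \cite{Ti,De}. Its constants depend only on $M,L,g_0,\kappa$ and $\psi$.

\begin{lem}\label{EXT}
Let $\alpha\in\acal(b)$, $0<w\le1$ and $0\le s\le1-w$, and put $U_t=\{\psi>s+tw\}$. Let $n\ge C$ be an integer with $e^n\ge w^{-1}+\alpha(U_0)$. Then there are $j\le\alpha(U_0)+Cnw^{-2}$ and $\nu\in j\bcal_j$ such that
\begin{enumerate}
\item $\|\nu/\om_0\|_{C^1(M)}\le e^{Cn}$;
\item $\nu\ge\alpha-e^{-n}$ on $U_1$, outside a set of Lebesgue measure at most $e^{-3n}$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The Hermitian metric.} Write $\alpha=dd^c\varphi$ with $\varphi=\log\|\mathbf f\|^2$. Let $\eta=e^{-3n}$ and $\tilde\alpha=(\alpha\mathbf 1_{U_0})*\rho_\eta$, so that $\tilde\alpha\le Ce^{7n}$. On $U_{1/5}$ we have $\tilde\alpha=dd^c(\varphi*\rho_\eta)$. There the function $\varphi*\rho_\eta-\varphi$ is the convolution of $\alpha\mathbf 1_{U_0}$ with a nonnegative kernel of integral $O(\eta^2)$. Hence
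\begin{equation}\label{exc}
\varphi*\rho_\eta-\varphi\ge0,\qquad\bigl|\{z\in U_{1/5}:\varphi*\rho_\eta-\varphi>1\}\bigr|\le Ce^{-5n}.
\end{equation}
Fix a positive form $\om_1=dd^c\log\|\mathbf s\|^2\in k_0\bcal_{k_0}$, and let $\ell=\lceil Anw^{-2}\rceil$ with $A$ a large constant. Put
$$\Omega=\tilde\alpha+\ell\,\om_1+\om_2 .$$
Here $\om_2$ is a multiple of a fixed smooth nonnegative form supported outside $\kappa(S)$. Its mass, less than $1$, is chosen so that the mass $j$ of $\Omega$ is an integer. Then $j\le\alpha(U_0)+Cnw^{-2}\le e^{3n}$ and $\Omega\le e^{8n}\om_0$.

Give $L^j$ a Hermitian metric with Chern form $\Omega$. Since $U_{1/5}$ is convex, $L^j$ has a holomorphic frame $\mathbf e$ on it with $|\mathbf e|^{-2}=e^{\varphi*\rho_\eta}\|\mathbf s\|^{2\ell}$. The vector of local sections $\mathbf F^0=(\mathbf f\otimes\mathbf s^{\otimes\ell})\,\mathbf e$ satisfies
$$|\mathbf F^0|^2=e^{\varphi-\varphi*\rho_\eta}\le1,$$
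and its density \eqref{density} is $\alpha+\ell\om_1\ge\alpha$.

\emph{The sections.} Choose cutoffs $\theta,\zeta:M\to[0,1]$ which are functions of $\psi$. We take $\theta$ compactly supported in $U_{1/5}$ and equal to $1$ on $U_{2/5}$. We take $\zeta=1$ outside $U_{2/5}$ and $\zeta=0$ on $U_{3/5}$. We may assume that $|\nabla\theta|\le C/w$ and $|\Delta\zeta|\le C/w^2$. If $A$ is large, the metric $|\cdot|^2e^{-40n\zeta}$ has curvature at least $\om_0-\operatorname{Ric}(\om_0)$. H\"ormander's theorem \cite{De}, applied to each component, gives $\mathbf v$ with $\bar\partial\mathbf v=\bar\partial\theta\cdot\mathbf F^0$ and
$$\int_M|\mathbf v|^2e^{-40n\zeta}\om_0\le C\int_M|\bar\partial\theta|^2|\mathbf F^0|^2e^{-40n\zeta}\om_0\le Cw^{-2}e^{-40n}.$$
Let $\boldsymbol\Sigma$ be an $L^2$-orthonormal basis of $H^0(M,L^j)$. It has at most $j+1$ elements. By the Ohsawa--Takegoshi theorem \cite{De}, $|\boldsymbol\Sigma|\ge1/C$ everywhere. Define
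$$\mathbf F=\bigl(\theta\mathbf F^0-\mathbf v,\ e^{-20n}\boldsymbol\Sigma\bigr),\qquad\nu=dd^c\log\|\mathbf F\|^2 .$$
The components of $\mathbf F$ are holomorphic and span $H^0(M,L^j)$, so $\nu\in j\bcal_j$. Moreover,
$$|\mathbf F|\ge e^{-20n}/C,\qquad\|\mathbf F\|_{L^2(M)}\le Ce^n,\qquad\|\mathbf F-(\mathbf F^0,0)\|_{L^2(U_{3/5})}\le Ce^{-18n}.$$

\emph{Pointwise bounds.} Since $\Omega\le e^{8n}\om_0$, on each disc of radius $e^{-4n}$ the bundle $L^j$ has a holomorphic frame whose norm lies between $1/C$ and $C$. In such a frame, Cauchy's estimates bound $\mathbf F,\mathbf F',\mathbf F''$ at the center by $e^{Cn}$. With \eqref{density} and the lower bound on $|\mathbf F|$, this proves (1).

At a point of $U_1$ the same estimates give
$$\|\mathbf F-(\mathbf F^0,0)\|\le Ce^{-14n},\qquad\|\mathbf F'-(\mathbf F^0,0)'\|\le Ce^{-10n},\qquad\|(\mathbf F^0)'\|\le Ce^{4n}.$$
If $|\mathbf F^0|^2\ge e^{-1}$ at this point, the densities of $\mathbf F$ and $\mathbf F^0$ therefore differ by at most $Ce^{-6n}$. Now (2) follows from \eqref{exc}.
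\end{proof}

\subsection{The lower bound}
Let $K=e^{\ga\la}$. We prove that
\begin{equation}\label{lower}
\gcal_\la\ge K\bigl(c\,\mcal_{h^\kappa}(\psi)-o(1)\bigr)\quad\text{in probability.}
\end{equation}
This suffices for Theorem \ref{GLOB}. Indeed, let $\kappa_0$ be a Riemann map from the interior of $S$ onto a simply connected domain of full area in $M$. Take $\kappa(z)=\kappa_0(z/(1+\ep))$. Then $\mcal_{h^\kappa}(\psi)\to\mcal_h(M)$ as $\ep$ and $r$ tend to $0$.

Fix $\delta,\eta>0$ with $(2+\delta)(1+\delta)+2\eta\le Q$. We work on an event of probability close to one on which the random constants in \eqref{reg} and \eqref{regM} are bounded by a deterministic number. The constants below may depend on this number.

\emph{Step 1: a local maximizer.} Choose $\alpha\in\acal(b)$ with $\ecal_{h^\kappa+\la}(\alpha;b)\ge\max(V_\la(h^\kappa;b)-1,0)$. By \eqref{refine} we can write $b=\ep_0\psi+\sum_ic_i'b_i$ with $\ep_0>0$ and $c_i'\ge0$. Proposition \ref{TRANS}, applied to $b$ and to the $b_i$, gives
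\begin{equation}\label{step1}
\ecal_{h^\kappa+\la}(\alpha;\psi)\ge K\bigl(c\,\mcal_{h^\kappa}(\psi)-o(1)\bigr).
\end{equation}
Replacing $(Q,\la)$ by $(Q',\la+1)$ increases $\ecal_{h^\kappa+\la}(\alpha;b)$ by $\int b\alpha+\frac{Q-Q'}2\int b\alpha\log\alpha$. Apply Proposition \ref{CRUDE} with $Q'$ slightly smaller than $Q$. For every fixed $\ep>0$ we get, with probability tending to one,
\begin{equation}\label{mass}
\int b\,\alpha\,(1+\log_+\alpha)\le K^{1+\ep}.
\end{equation}
Recall that $b$ is bounded below on the support of $\psi$.

\emph{Step 2: removing the peaks.} Write $\ecal_{h^\kappa+\la}(\alpha;\psi)=\sum_l\ecal_l$ as in Proposition \ref{CRUDE}, and put
$$m_l=\int\psi\alpha_l,\qquad T_n=\sum_{l>n}m_l,\qquad J_n=\sum_{l>n}(l-n)m_l=\sum_{l\ge n}T_l .$$
Let $n_0=\lceil\la^2\rceil$. For $l\ge n_0$ and large $\la$, the estimates \eqref{level}, \eqref{reg} and \eqref{mass} give $\ecal_l\le-\eta\,l\,m_l+CK^{1+\ep}e^{-\delta l/2}$. Hence
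\begin{equation}\label{step2}
\sum_{l\le n}\ecal_l\ge\ecal_{h^\kappa+\la}(\alpha;\psi)+\eta J_n-1,\qquad n\ge n_0 .
\end{equation}

\emph{Step 3: cutting and extending.} Let $w=1/\lceil K^{1/4}\rceil$ and $n_0\le n\le n_1:=\lfloor K^{1/10}\rfloor$. For $s\in\{0,w,\dots,1-w\}$ put
$$\psi^s=\min\bigl(1,(\psi-s)_+/w\bigr),\qquad g=\psi^s\alpha^{[n]} .$$
The average of $\psi^s$ over $s$ is $\psi$. Let $\nu$ be given by Lemma \ref{EXT}. Since $g\le\min(\alpha,e^{2n+2})$, part (2) of that lemma gives $\int(g-\nu)_+\le\alpha(U_0\setminus U_1)+C$. Also $\|\nu-g\|_{L^1}=2\int(g-\nu)_++j-\int g$. Hence
$$\|\nu-g\|_{L^1}\le CB_s,\qquad B_s=\alpha(U_0\setminus U_1)+\int\psi^s\bigl(\alpha-\alpha^{[n]}\bigr)+nw^{-2}.$$
By Lemmas \ref{GRAD} and \ref{EXT}, both $\nu$ and $g$ are bounded by $e^{Cn}$ in $L^\infty$ and in $W^{1,1}$. Apply \eqref{regM} to $\nu-g$ with $r=e^{-2Cn}$. For the entropy, use the inequality
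$$|x\log x-y\log y|\le(1+Cn)|x-y|+1,\qquad x,y\in[0,e^{Cn}].$$
Since $\la\le n$, we obtain $|E_{h+\la}(\nu)-E_{h+\la}(g)|\le C_2nB_s$, with $C_2\ge1+\eta$ independent of $\ep$. As $g\le\alpha$, it follows that
$$\gcal_\la\ge E_{h+\la}(\nu)\ge\langle h^\kappa+\la,g\rangle-\frac Q2\int g\log\alpha-C_2nB_s .$$
Now average over $s$. The sets $U_0\setminus U_1$ are disjoint for different $s$, so the average of $B_s$ is at most $CwK^{1+\ep}+T_n+nw^{-2}$. If $\ep<\frac1{10}$, then \eqref{step2} gives
\begin{equation}\label{step3}
\gcal_\la\ge\ecal_{h^\kappa+\la}(\alpha;\psi)+\eta J_n-C_2nT_n-o(K),\qquad n_0\le n\le n_1 .
\end{equation}

\emph{Step 4: choice of $n$.} Put $\theta=\eta/C_2$ and take $\ep<\theta/10$. If $\eta J_n\ge C_2nT_n$ for some $n\in[n_0,n_1]$, we use this $n$. Otherwise $J_{n+1}=J_n-T_n\le(1-\theta/n)J_n$ throughout the range. By \eqref{mass}, $J_{n_0}\le CK^{1+\ep}$, and so
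$$n_1T_{n_1}\le2J_{\lfloor n_1/2\rfloor}\le CK^{1+\ep}(n_0/n_1)^\theta=o(K).$$
We then use $n=n_1$. In both cases \eqref{step1} and \eqref{step3} imply \eqref{lower}. \qed

\section{\label{LARGEK}The large $k$ limit}

Set $c_Q=e\ga c$ and $\Lambda=\ga^{-1}\log(c_Q\mcal_h(M))$. By Theorem \ref{GLOB}, all $F_j=F_j(h)$ are finite almost surely.

\subsection{Degrees at most $k$}
Let $F_k^*=\max_{j\le k}F_j$. We first show that
\begin{equation}\label{star}
F^*_k-\frac\ga4\log k\to\Lambda\quad\text{in probability.}
\end{equation}
Put $A=c\,\mcal_h(M)$ and $a_j=F_j-\frac Q2\log j+\ga^{-1}\log k$. By Theorem \ref{GLOB}, every sequence of degrees $k$ has a subsequence along which, almost surely,
\begin{equation}\label{Leg}
\sup_j\ \frac jk\,(a_j+s)=k^{-1}\gcal_{\ga^{-1}\log k+s}\longrightarrow Ae^{\ga s}
\end{equation}
for all rational $s$. By monotonicity, the convergence is locally uniform in $s\in\R$.

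For $j\in[k/2,k]$, choose $s$ with $\ga Ae^{\ga s}=j/k$. Since $\frac Q2-\frac1\ga=\frac\ga4$, \eqref{Leg} gives $F_j\le\frac\ga4\log j+\Lambda+o(1)$, uniformly in $j$. By \eqref{super}, $F_{2j}\ge F_j$, so these values of $j$ suffice for the upper bound in \eqref{star}.

Conversely, fix $x<1$ and choose $s_0$ with $\ga Ae^{\ga s_0}=x$. Let $j$ attain the supremum in \eqref{Leg} at $s_0$, up to $1/k$. Comparing with $s$ on either side of $s_0$ shows that $j/k\to x$. It follows that $F_j=\frac\ga4\log j+\Lambda+o(1)$. Letting $x\to1$ proves \eqref{star}.

\subsection{Degree exactly $k$}
We prove Theorem \ref{MAIN1}(2). Since $F_k\le F_k^*$, only the lower bound is needed. The function $F_k^*$ is a supremum of continuous affine functions of $h$. By \eqref{star} and Lemma \ref{EHR}, the deficits $d_k=(\frac\ga4\log k-F_k^*)_+$ have bounded means.

We claim that for every $l\ge k_0$,
\begin{equation}\label{greedy}
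lF_l\ge\frac\ga4\,l\log l-Cl-2\sum_{k_0\le2^i\le l}2^id_{2^i}-C(h),
\end{equation}
where $C(h)$ is finite and independent of $l$. Start with the remainder $l-k_0$. Whenever the remainder lies in $[2^i,2^{i+1})$ with $2^i\ge k_0$, subtract from it a degree $j\le2^i$ with $F_j=F^*_{2^i}$. The total $t_i$ subtracted at stage $i$ is less than $2^{i+1}$. At the end, $l_0=l-\sum t_i$ lies in $[k_0,2k_0)$. By \eqref{super},
$$lF_l\ge l_0F_{l_0}+\sum_it_i\Bigl(\frac\ga4\log2^i-d_{2^i}\Bigr).$$
Since $\sum_it_i\log(l/2^i)\le Cl$, this gives \eqref{greedy}.

Now let $j\le k-k_0$ attain $F^*_{k-k_0}$, and put $l=k-j$. Fix a small $\delta>0$. Applying \eqref{star} to $k-k_0$ and to $\lfloor(1-\delta)k\rfloor$ shows that $l\le\delta k$ with probability tending to one. On that event, \eqref{super} and \eqref{greedy} give
$$F_k-\frac\ga4\log k\ge\Lambda-\delta|\Lambda|-C\delta\log\frac1\delta-\frac2k\sum_{k_0\le2^i\le\delta k}2^id_{2^i}-o(1).$$
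The term containing the sum has mean $O(\delta)$. Letting $\delta\to0$ finishes the proof. \qed

\subsection{The maximizers}
We prove parts (1) and (3) of Theorem \ref{MAIN1}.

The supremum $F_k$ is also finite when $Q$ is replaced by some $Q'\in(2,Q)$. Hence a maximizing sequence $\om_{P_n}$ has bounded entropy. Normalize $\operatorname{Tr}P_n=1$ and pass to a limit $P$. The potentials converge in $L^1$, so the weak limit of $\om_{P_n}$ has an atom at each zero of $\bar sPs$. Bounded entropy excludes atoms. So $\om_P\in\overline\bcal_k$, the convergence is smooth, and $\om_P$ is a maximizer.

For $u\in C^\infty(M)$, $t\in\R$ and $\om\in\overline\bcal_k$ we have
\begin{equation}\label{subgrad}
t\int_Mu\,\om\le F_k(h+tu)-E_h(\om).
\end{equation}
The convex function $t\mapsto F_k(h+tu)$ is differentiable at almost every $t$. By Fubini's theorem and the Cameron--Martin theorem, it is almost surely differentiable at $0$. By \eqref{subgrad}, its derivative there equals $\int u\,\om$ for every maximizer $\om$. Taking $u$ in a countable dense set proves uniqueness.

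Finally, take $\om=\om'_k$ in \eqref{subgrad}. By part (2), applied to $h$ and to $h+tu$, the right side converges in probability to
$$\frac1\ga\log\frac{\int e^{\ga tu}\,d\mcal_h}{\mcal_h(M)} .$$
Dividing by $t$ and letting $t\to0$ from both sides gives $\int u\,\om_k'\to\mcal_h(u)/\mcal_h(M)$ in probability. \qed

\subsection{The path integral}
We prove Theorem \ref{MAIN2}.

(1) No basis enters the definitions. Let $dm_{g_0}(h)=e^{-\frac Q{4\pi}\int R_0h\,\om_0}\,d\Prob(X)\,da$, where $h=X+a$ and $a\in\R$. The measure $d\Prob(X)\,da$ depends only on the conformal structure. The Cameron--Martin theorem gives, as in \cite{GRV},
$$\int\Psi(h)\,dm_{e^\tau g_0}(h)=e^{\frac{Q^2}{16\pi}S_L(\tau)}\int\Psi\bigl(h-\tfrac Q2\tau\bigr)\,dm_{g_0}(h).$$
Choose $\varrho\ge0$ with $\int\varrho(a)e^{-Q\chi a}da=1$. Since $F_k(X+a)=F_k(X)+a$, integration over $a$ shows that
$$Z_k\int\Phi\,d\mu_k=\int\Phi(\om_k(h))\,\varrho\bigl(F_k(h)-\tfrac Q2\log k\bigr)\,dm_{g_0}(h).$$
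The same formula holds for $\mu_{k,\beta}$, with $\Phi(\om_k(h))$ replaced by the average of $\Phi$ against the normalized measure $e^{\beta E_h}d\pi_k$. The functional $E_h$ is unchanged under $(g_0,h)\mapsto(e^\tau g_0,h-\frac Q2\tau)$, and (1) follows.

(2) By Theorem \ref{MAIN1}(2),
$$k^{Q\chi/\ga}\,W_k=W\,e^{Q\chi(F_k(X)-\frac\ga4\log k)}\longrightarrow W\,\bigl(c_Q\mcal_X(M)\bigr)^{Q\chi/\ga}$$
in probability. We have $\chi\le0$, and $W$ is log-normal. Lemma \ref{EHR}, applied to $F_k-\frac\ga4\log k$, therefore shows that these variables are bounded in $L^2$. So they converge in $L^1$. Together with Theorem \ref{MAIN1}(3), this proves both assertions.

(3) Fix $k$ and $X$. The set where $E_X>F_k(X)-\frac1{2k}$ is open and nonempty in $\bcal_k$, so it has positive $\pi_k$-measure. Hence the normalized measure $e^{\beta E_X}d\pi_k$ of the set $\{E_X<F_k(X)-\frac1k\}$ tends to $0$ as $\beta\to\infty$. Take $\beta_k$ so large that the expectation of this mass is at most $1/k$. A sample $\om_k'$ from this measure then satisfies the hypothesis of Theorem \ref{MAIN1}(3), and we conclude as in (2). \qed

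\begin{thebibliography}{GHPR}

\bibitem[APPS]{APPS} M. Ang, M. Park, J. Pfeffer and S. Sheffield, \emph{Brownian loops and the central charge of a Liouville random surface}, arXiv:2005.11845.

\bibitem[BE]{BE} B. von Bahr and C.-G. Esseen, \emph{Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$}, Ann. Math. Statist. 36 (1965).

\bibitem[BP]{BP} N. Berestycki and E. Powell, \emph{Gaussian free field and Liouville quantum gravity}, Cambridge University Press.

\bibitem[BW]{BW} N. Berestycki and M. D. Wong, \emph{Weyl's law in Liouville quantum gravity}, arXiv:2307.05407.

\bibitem[CIM]{CIM} J. Cotler, V. Ivo and J. Maldacena, \emph{Renormalization in Liouville gravity and stochastic inflation}, arXiv:2608.26244.

\bibitem[DM]{DM} G. Dal Maso and L. Modica, \emph{Nonlinear stochastic homogenization and ergodic theory}, J. Reine Angew. Math. 368 (1986).

\bibitem[Da]{Da} F. David, \emph{Conformal field theories coupled to 2-D gravity in the conformal gauge}, Mod. Phys. Lett. A 3 (1988).

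\bibitem[DKRV]{DKRV} F. David, A. Kupiainen, R. Rhodes and V. Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. 342 (2016).

\bibitem[DRV]{DRV} F. David, R. Rhodes and V. Vargas, \emph{Liouville quantum gravity on complex tori}, J. Math. Phys. 57 (2016).

\bibitem[De]{De} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem[DK]{DK} J. Distler and H. Kawai, \emph{Conformal field theory and 2D quantum gravity}, Nucl. Phys. B 321 (1989).

\bibitem[DS]{DS} B. Duplantier and S. Sheffield, \emph{Liouville quantum gravity and KPZ}, Invent. Math. 185 (2011).

\bibitem[Eh]{Eh} A. Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983).

\bibitem[FKZ]{FKZ} F. Ferrari, S. Klevtsov and S. Zelditch, \emph{Random K\"ahler metrics}, Nucl. Phys. B 869 (2013), arXiv:1107.4575.

\bibitem[GRV]{GRV} C. Guillarmou, R. Rhodes and V. Vargas, \emph{Polyakov's formulation of $2d$ bosonic string theory}, Publ. Math. IH\'ES 130 (2019), arXiv:1607.08467.

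\bibitem[GHPR]{GHPR} E. Gwynne, N. Holden, J. Pfeffer and G. Remy, \emph{Liouville quantum gravity with matter central charge in $(1,25)$: a probabilistic approach}, arXiv:1903.09111.

\bibitem[GS]{GS} E. Gwynne and J. Sung, \emph{The Minkowski content measure for the Liouville quantum gravity metric}, arXiv:2211.04701.

\bibitem[HS]{HS} N. Holden and X. Sun, \emph{Convergence of uniform triangulations under the Cardy embedding}, Acta Math. 230 (2023).

\bibitem[HY]{HY} N. Holden and P. Yu, \emph{The circle packing and Riemann uniformization embedding of the tree-weighted planar maps converges to Liouville quantum gravity}, arXiv:2610.10505.

\bibitem[HMP]{HMP} X. Hu, J. Miller and Y. Peres, \emph{Thick points of the Gaussian free field}, Ann. Probab. 38 (2010).

\bibitem[KZ]{KZ} S. Klevtsov and S. Zelditch, \emph{Heat kernel measures on random surfaces}, arXiv:1505.05546.

\bibitem[KPZ]{KPZ} V. Knizhnik, A. Polyakov and A. Zamolodchikov, \emph{Fractal structure of 2D quantum gravity}, Mod. Phys. Lett. A 3 (1988).

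\bibitem[LRV]{LRV} H. Lacoin, R. Rhodes and V. Vargas, \emph{Path integral for quantum Mabuchi K-energy}, arXiv:1807.01758.

\bibitem[Ne]{Ne} O. Nerman, \emph{On the convergence of supercritical general (C-M-J) branching processes}, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem[Op]{Op} OpenAI, \emph{Canonical conformal limits of subcritical FK planar maps}, preprint (2026), github.com/openai/math.

\bibitem[PV]{PV} G. Paouris and P. Valettas, \emph{A Gaussian small deviation inequality for convex functions}, Ann. Probab. 46 (2018).

\bibitem[PY]{PY} G. Papandreou and A. Yuille, \emph{Perturb-and-MAP random fields}, Proc. IEEE Int. Conf. on Computer Vision (2011).

\bibitem[Ti]{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\end{thebibliography}

\end{document}
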